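# Low regularity well-posedness of the time-like minimal surface equation, down to scaling in dimensions $n\ge4$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the time-like minimal surface equation on $\mathbb R^{1+n}$ is locally well-posed in $H^s\times H^{s-1}$ for every $s$ above the scaling exponent $s_c=\frac n2+1$ when $n\ge4$. We also prove well-posedness for $s>s_c+\frac1{12}$ when $n=3$, and for $s>s_c+\frac14$ when $n=2$. This lowers the known threshold in every dimension $n\geq 2$.

## 1. Introduction

We study
$$-\partial_t\frac{u_t}{\sqrt{1-u_t^2+|\nabla u|^2}}+\nabla\cdot\frac{\nabla u}{\sqrt{1-u_t^2+|\nabla u|^2}}=0\tag{1.1}$$
with data $u[0]=(u_0,u_1)\in\mathcal H^s=H^s\times H^{s-1}$. The table lists the numbers $\sigma$ for which local well-posedness holds when $s>s_c+\sigma$.

| | $n=2$ | $n=3$ | $n\ge4$ |
|---|---|---|---|
| Smith–Tataru [ST] (general equations, $n\le5$) | 3/4 | 1/2 | 1/2 |
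| Ai–Ifrim–Tataru [AIT] | 3/8 | 1/4 | 1/4 |
| Moschidis–Rodnianski [MR] | | 1/6 | 1/6 |
| **This paper** | **1/4** | **1/12** | **0** |

The theorem of [MR] concerns small data on $\mathbb T^3$, in any codimension. Its extension to $n\ge4$ is stated there in a remark. For radial data and $n=2$, Wang and Zhou [WZ1] reach the critical space.

**Theorem 1.** *Let $\sigma_2=\frac14$, $\sigma_3=\frac1{12}$, and $\sigma_n=0$ for $n\ge4$. Let $s>s_c+\sigma_n$. Let $\mathcal U_M$ be the set of data with $\|u[0]\|_{\mathcal H^s}<M$ and $\inf(1+|\nabla u_0|^2-u_1^2)>1/M$. There are $T=T(M,s,n)>0$ and a continuous map $\mathcal U_M\to C([-T,T];\mathcal H^s)$, $u[0]\mapsto u[\cdot]$, with the following properties.*

1. *$u$ is a time-like solution of (1.1) with the given data, and $\|u[t]\|_{\mathcal H^s}\lesssim_M\|u[0]\|_{\mathcal H^s}$.*
2. *If $u[0]\in\mathcal H^{s'}$ with $s'>s$, then $u[\cdot]\in C([-T,T];\mathcal H^{s'})$. In particular, each solution is the unique limit of smooth solutions.*
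3. *Any two of these solutions satisfy $\|(u-u')[t]\|_{\mathcal H^1}\lesssim_M\|(u-u')[0]\|_{\mathcal H^1}$.*

This is Hadamard well-posedness as in [AIT], with $\mathcal H^1$ as the weak topology. For $n\ge4$ it covers the whole subcritical range. For $s\le s_c$ the time-like condition is not even open in $\mathcal H^s$. We do not claim optimality for $n=2,3$.

**Method.** The proofs in [AIT] and [MR] use Strichartz estimates, which lose derivatives. We use bilinear $L^2$ estimates instead. There are two main steps.

First, as in [AIT], we consider the solutions $u^\nu$ with data truncated at frequency $\nu$. We parametrize these surfaces so that they move normally as $\nu$ varies. The variation of the metric is then quadratic and has a null structure. The use of the Gauss equation and of a gauge that improves the metric is due to [MR]. Our gauge is different, and is modelled on Nash's iteration [N] and Tao's caloric gauge [T].

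Second, we prove bilinear estimates for such metrics by an interaction Morawetz identity in space-time, localized in angle. They lose only an arbitrarily small power of the lower frequency when $n\ge4$. For null forms the same is true in all dimensions. Related physical-space arguments appear in [PV], [IT], [KRT] and [WZ2], and angular localization for Lipschitz metrics appears in [KST].

We use only the classical theory of smooth solutions [HKM] (existence, smooth dependence, finite speed of propagation, and continuation while $\partial^2u$ is bounded), standard hypersurface geometry, and standard harmonic analysis.

## 2. Set-up

### 2.1. Parameters and notation

Put $d=n+1$, $\ell=2\sigma_n$ and $\kappa=\frac{n-1}2+\ell$. Note that $\kappa\ge1$. Fix $\sigma$ and $s_0$ with
$$\sigma_n<\sigma<s_0-s_c<\min(\tfrac12,s-s_c),$$
and put $s_1=s_c+\sigma$. Then choose, in this order:

- $\delta>0$ with $4\delta<\min(2\sigma-\ell,\frac12-\sigma)$;
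- $0<\eta\ll\delta$;
- a large constant $K$ and a large even integer $J>s+n+2$;
- $0<\varepsilon\ll1$, and then $0<\varepsilon_0\ll\varepsilon$.

Implicit constants do not depend on $\varepsilon$ or $\varepsilon_0$.

The parameters $\nu,\tau,\Lambda\ge1$ are continuous. A dot denotes $\nu\partial_\nu$, and $d^\times\nu=d\nu/\nu$. The symbol $\partial^j$ denotes space-time derivatives of order $j$, and $\|\cdot\|$ is the space-time $L^2$ norm. A solution is called smooth if all its derivatives lie in $C_tL^2_x$.

### 2.2. The small data statement

To allow localization later, we consider oblique graphs
$$\mathbf X(x)=(x,0)+u(x)\mathbf e,\qquad \mathbf e=(c,1),\qquad x=(t,x^1,\dots,x^n),$$
in $(\mathbb R^d\times\mathbb R,\ m+dz^2)$. Here $m$ is the Minkowski metric and $c$ lies in a fixed bounded subset of $\mathbb R^d$.

For small $\partial u$, the induced metric $g=m+O(\partial u)$ and the unit normal $\mathbf n$ are smooth functions of $\partial u$, and $\langle\mathbf e,\mathbf n\rangle=1+O(\partial u)$. The second fundamental form is $k=\langle\mathbf e,\mathbf n\rangle\partial^2u$. The minimal surface equation is
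$$g^{\alpha\beta}(\partial u)\partial_\alpha\partial_\beta u=0.\tag{2.1}$$

Let $\mathsf M_\nu=\chi_0(\nu)\chi_1(D_x/\nu)$, where $\chi_0,\chi_1$ are smooth, $\chi_0=0$ near $1$, $\chi_0=1$ on $[2,\infty)$, and $\chi_1\in C_c^\infty(\mathbb R^n)$ equals $1$ near $0$. Given data $\mathbf u$, let $u^\nu$ solve (2.1) with data $\mathsf M_\nu\mathbf u$, and put $v^\nu=\dot u^\nu$. Thus $u^1=0$, and $v^\nu[0]$ has frequencies $\langle\xi\rangle\sim\nu$.

We consider $u^\nu$ on $\Omega_\nu=\{|t|\le1+1/\nu\}$. On this slab we write $\|v\|_{(j)}=\sup_t\sum_{i\le j}\|\partial^iv(t)\|_{L^2}$.

**Proposition 2.** *If $\|\mathbf u\|_{\mathcal H^{s_0}}\le\varepsilon_0$, then each $u^\nu$ exists and is smooth on $\Omega_\nu$, and*
$$\|v^\nu\|_{(j)}\lesssim\nu^j\|v^\nu[0]\|_{\mathcal H^0}\qquad(0\le j\le J).\tag{2.2}$$
*Every smooth solution $v$ of the linearization of (2.1) at $u^\nu$ satisfies*
$$\|v\|_{(1)}\lesssim\|v[0]\|_{\mathcal H^1}.\tag{2.3}$$

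The proof is a continuity argument in $\nu$, completed in Section 6. Assume that $u^\nu$ exists on $\Omega_\nu$ for $\nu\le L$, and that in this range
$$\|v^\nu\|_{(j)}\le\varepsilon\nu^{j-s_0}\quad(j\le J),\qquad\|v^\nu\|_{(2J)}\le\varepsilon\nu^{2J}.\tag{B1}$$
A second assumption, (B2), is stated in §2.4. Until Section 7 we take $\nu,\tau,\Lambda\le L$.

Since $s_0>s_1$ and $J$ is large, interpolation and integration in $\nu$ give
$$\|u^\nu[t]\|_{\mathcal H^{s_1}}\lesssim\varepsilon,\qquad|\partial^jv^\nu|\lesssim\varepsilon\nu^{j-1-\sigma}\quad(j\le J+9).\tag{2.4}$$
The last bound also holds for $u^\nu$ when $j\ge2$.

### 2.3. Normal coordinates

Write $v^\nu\mathbf e=\phi^\nu\mathbf n+Y^\alpha\partial_\alpha\mathbf X^\nu$. Both $\phi^\nu$ and $Y$ equal $v^\nu$ times a smooth function of $\partial u^\nu$. Hence $|\partial^jY|\lesssim\varepsilon\nu^{j-1-\sigma}$ for $j\le J+8$.

Let $\dot\Phi^\nu=-Y\circ\Phi^\nu$ with $\Phi^1=\mathrm{id}$. Since $|Y|\le1/\nu$, the backward flow takes $\Omega_\Lambda$ into $\Omega_\nu$ for $\nu\le\Lambda$. So the domains $D_\nu=(\Phi^\nu)^{-1}\Omega_\nu$ are well defined and decrease with $\nu$. Gronwall's inequality gives
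$$|\Phi^\nu-\mathrm{id}|+|\partial\Phi^\nu-I|\lesssim\varepsilon,\qquad|\partial^j\Phi^\nu|\lesssim\nu^{j-1}\quad(1\le j\le J+8).$$

From now on we use the coordinates $y=(\Phi^\nu)^{-1}x$. The level sets $\Sigma_t$ of $t$ in $D_\nu$ are graphs of slope $O(\varepsilon)$ over $\{y^0=0\}$.

In these coordinates the surfaces move with velocity $\phi\mathbf n$. Let $\nabla$ be the Levi-Civita connection of $g$, with Christoffel symbols $\Gamma$, and put $U=k^{\alpha\beta}k_{\alpha\beta}$. The variation formulas, the Jacobi equation and Simons' identity read
$$\dot g_{\alpha\beta}=-2\phi k_{\alpha\beta},\qquad\dot k_{\alpha\beta}=\nabla_\alpha\nabla_\beta\phi-\phi k_{\alpha\gamma}k^\gamma_\beta,\qquad(\nabla^\alpha\nabla_\alpha+U)\phi=0,\qquad(\nabla^\alpha\nabla_\alpha+U)k=0.\tag{2.5}$$
The tensor $k$ is trace-free, and $\nabla k$ is totally symmetric. Each component of the curvature $\mathrm{Rm}$ is a component of some $k_{\cdot\alpha}\wedge k_{\cdot\beta}$. In particular $\det g=-1$ and $\nabla_\alpha k^{\alpha\beta}=0$, so
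$$\dot U=\partial_\alpha A^\alpha+2\phi\operatorname{tr}k^3,\qquad A^\alpha=2k^{\alpha\beta}\partial_\beta\phi.\tag{2.6}$$

The chain rule and integration of $\dot g$ give, for $j\le J+4$,
$$|\partial^j\phi|\lesssim\varepsilon\nu^{j-1-\sigma},\quad|\partial^jk|\lesssim\varepsilon\nu^{j+1-\sigma},\quad|g-m|\lesssim\varepsilon^2,\quad|\partial^j\Gamma|\lesssim\varepsilon^2\nu^{j+1-2\sigma}.\tag{2.7}$$
By (B1) we also have $|\partial^jv^\nu|\lesssim\varepsilon\nu^{j+n}$ in the $x$ coordinates for $j\le2J-n$. The chain rule then gives
$$\varepsilon^{-1}|\partial^j\phi|+|\partial^jg|+|\partial^j\partial\Phi|\lesssim\nu^{j+C(n)}\qquad(j\le3J/2).\tag{2.8}$$
The exponent $C(n)$ is independent of $J$, because at most one factor in each term carries more than $J$ derivatives.

Extend $\dot g^{\alpha\beta}=2\phi k^{\alpha\beta}$ from $D_\nu$ to $\mathbb R^d$ by Seeley reflection in $y^0$, cut off at distance $1/\nu$. Call the result $H_\nu$. It is supported in $|y^0|\le4$ and satisfies
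$$|\partial^jH_\nu|\lesssim\varepsilon^2\nu^{j-2\sigma}\qquad(j\le4).\tag{2.9}$$
Define
$$G_\Lambda=m^{-1}+\int_1^\Lambda H_\nu\,d^\times\nu,\qquad\Box_\Lambda=\partial_\alpha G_\Lambda^{\alpha\beta}\partial_\beta.$$
For subscripts less than $1$ put $G=m^{-1}$. On $D_\Lambda$, the operator $\Box_\Lambda$ is the scalar wave operator of $g^\Lambda$.

### 2.4. Weights and norms

Put $a_\nu=\varepsilon\nu^{1/2-\sigma+\delta}$. The hypothesis $2\sigma>\ell$ enters through
$$a_\nu^2\nu^\ell\le\varepsilon^2\nu^{1-2\delta},\qquad\nu^{-2\sigma}\le\nu^{-\ell}.\tag{2.10}$$
For $y\in\mathbb R^d$ and $\xi\in\mathbb C^d$ define
$$W^0_\nu(y,\xi)=\sup_{y'\in D_\nu}\frac1{1+\nu|y-y'|}\Big[\sum_{j\le J+2}\frac{\nu^{2-j-\ell}}{a_\nu}|\partial^j\phi^\nu(y')||\xi|+\sum_{j\le J+1}\frac{\nu^{1-j}}{a_\nu}|\xi\wedge\partial\partial^j\phi^\nu(y')|+\nu^{\frac12-\delta}1_{\partial D_\nu}(y')|\xi|\Big].$$
Then set
$$W_\nu=W^0_\nu+\int_1^\nu(\tau/\nu)^{\frac12-\sigma}W^0_\tau\,d^\times\tau,\qquad w_\nu(y)=\min_{|\xi|=1}W_\nu(y,\xi),\qquad b_\nu=\frac{\nu^{1-\ell}}{a_\nu}\big(|\partial^2\phi^\nu|+\nu|\partial\phi^\nu|\big).$$

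Call a family of seminorms $Q(y,\cdot)$ *$\nu$-slow* if $Q(y,\xi)\le(1+\nu|y-y'|)Q(y',\xi)$. We write $Q(V)$ for the function $y\mapsto Q(y,V(y))$. The norms $W_\nu$ are $\nu$-slow. The definitions and (2.7) give
$$W_\nu(\xi)\lesssim\min(\nu^\ell w_\nu,\nu^{1/2})|\xi|,\qquad b_\nu\lesssim\nu w_\nu,\qquad\int_1^\nu a_\tau W_\tau\,d^\times\tau\lesssim a_\nu W_\nu.\tag{2.11}$$
The last inequality also holds for $w$. Within distance $O(1/\nu)$ of $\partial D_\nu$ we have $w_\nu\gtrsim\nu^{1/2-\delta}$.

For functions on $D_\Lambda$ put $\|\psi\|_{H(t)}=\|(\psi,\partial\psi)\|_{L^2(\Sigma_t)}$ and
$$\|\psi\|_S=\sup_t\|\psi\|_{L^2(\Sigma_t)}+\sup_{\nu\le\Lambda}\|w_\nu\psi\|,\qquad\|\psi\|_{S^1}=\sup_t\|\psi\|_{H(t)}+\sup_{\nu\le\Lambda}\big(\|W_\nu(\partial\psi)\|+\|b_\nu\psi\|\big).$$
These norms are applied to tensors componentwise. Let
$$E_j[f]=\|f\|_S+\sum_{i\le j}\Lambda^{-i-1}\|\nabla^if\|_{S^1}.$$
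Since $|\Gamma|\lesssim\Lambda$, we have $\|\nabla^if\|_S\lesssim\Lambda^iE_j[f]$ for $i\le j+1$. The second bootstrap assumption is
$$E_J[\phi^\Lambda]\le\varepsilon\Lambda^{-s_0}\qquad(\Lambda\le L).\tag{B2}$$

Finally, let $\|F\|_{N_\Lambda}$ be the infimum of the constants $C$ such that $|F|\le C\int w_\tau q_\tau\,d\pi(\tau)$, for some probability measure $\pi$ on $[1,\Lambda]$ and some functions $q_\tau\geq0$ with $\|q_\tau\|\le1$.

## 3. Null structure

In $\xi\wedge\nabla^jk$ and $W(\nabla^jk)$ we regard $\nabla^jk$ as a covector in one index of $k$, and sum over the other indices.

**Lemma 3.** *On $D_\nu$, dropping the index $\nu$, we have for $j\le J$*
$$|\nabla^jk|+\nu^2|\nabla^j\phi|\lesssim a\nu^{j+\ell}w,\qquad|\xi\wedge\nabla^jk|+|\xi_\beta\partial^jk^{\alpha\beta}|\lesssim a\nu^jW(\xi),\tag{3.1}$$
$$|\nabla^j\mathrm{Rm}|\lesssim\varepsilon^2\nu^{j+1}w^2,\qquad|\partial\partial_\alpha H^{\alpha\beta}|\lesssim\varepsilon^2\nu^{1-2\delta}w^2,\tag{3.2}$$
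$$|k|^2\lesssim\varepsilon^2\log(2\nu)\int_1^\nu\tau^{\ell-2\delta}w_\tau b_\tau\,d^\times\tau.\tag{3.3}$$
*On all of $\mathbb R^d$,*
$$|(\partial^jH)\xi|\lesssim\varepsilon^2\nu^{j-1-2\delta}\,w\,W(\xi)\qquad(j=0,1).\tag{3.4}$$

*Proof.* By (2.5), (2.7) and (2.10),
$$|\partial^j(\dot k-\partial^2\phi)|\lesssim\nu^{-2\sigma}\sum_{i\le j+1}\nu^{j+2-i}|\partial^i\phi|\lesssim a\nu^jw.$$
Integrating with (2.11) gives $|\partial^jk|\lesssim a\nu^{j+\ell}w$ and $|\xi\wedge\partial^jk|\lesssim a\nu^jW(\xi)$. Exchanging $\partial^j$ and $\nabla^j$ produces terms that contain $\Gamma$ or its derivatives. These gain $\nu^{-2\sigma}\le\nu^{-\ell}$, so they are acceptable. Since $k$ is trace-free,
$$g^{\beta\gamma}\xi_\beta\nabla^jk_{\alpha\gamma}=g^{\beta\gamma}\big(\xi_\beta\nabla^jk_{\alpha\gamma}-\xi_\alpha\nabla^jk_{\beta\gamma}\big).$$
This proves (3.1). On $D_\nu$, (3.4) follows from (3.1) and (2.10). Outside $D_\nu$ it follows from (2.9) and the lower bound for $w$ near $\partial D_\nu$.

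At a given point, choose a unit vector $\xi$ with $W(\xi)=w$. Split any $\xi'$ into parts parallel and orthogonal to $\xi$. By (2.11),
$$W(\xi')\lesssim w\big(|\xi'|+\nu^\ell|\xi\wedge\xi'|\big).$$
Consequently
$$W(\nabla^jk)+\nu W(\partial\partial^j\phi)\lesssim a\nu^{j+\ell}w^2.$$
Now insert the covectors $\nabla^ik$ and $\partial\partial^i\phi$ into the second bound of (3.1). With the Gauss equation and (2.10), this gives the first part of (3.2). With the identity
$$\partial_\alpha H^{\alpha\beta}=2k^{\alpha\beta}\partial_\alpha\phi-2\phi\Gamma^\beta_{\alpha\gamma}k^{\alpha\gamma}$$
it gives the second part, since the term containing $\Gamma$ again gains $\nu^{-\ell}$.

Finally, $|\dot k|\lesssim a\nu^{\ell-1}b+\nu^{-2\sigma}|k|$. Gronwall's inequality, Cauchy–Schwarz and $b\lesssim\nu w$ give (3.3). ∎

**Lemma 4.** *Let $\phi=\phi^\Lambda$ and $k=k^\Lambda$, and let $\Box_\Lambda$ act on components. Then*
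$$\|\Box_\Lambda\nabla^j\phi\|_{N_\Lambda}\lesssim\varepsilon^2\Lambda^{j+1}E_j[\phi]\qquad(j\le J).$$
*For $f\in\{k,\Lambda^2\phi\}$,*
$$\|\Box_\Lambda\nabla^jf\|_{N_\Lambda}\lesssim\varepsilon^2\Lambda^{j+1}\big(E_j[k]+\Lambda^2E_j[\phi]\big)\qquad(j\le2J).$$

*Proof.* Let $\Psi=\nabla^jf$. Write $I(l,\gamma)$ for the index string $I$ with $i_l$ replaced by $\gamma$. Then
$$\Box_\Lambda\Psi_I=\nabla^\alpha\nabla_\alpha\Psi_I+\sum_lg^{\alpha\beta}\big(2\Gamma^\gamma_{\alpha i_l}\nabla_\beta\Psi_{I(l,\gamma)}+\partial_\alpha\Gamma^\gamma_{\beta i_l}\Psi_{I(l,\gamma)}\big)+O(|\Gamma|^2|\Psi|).$$
We use four facts.

- By (2.5), $\nabla^\alpha\nabla_\alpha\Psi$ is a sum of contractions of $\nabla^p\mathrm{Rm}\otimes\nabla^qf$ with $p+q=j$.
- $\nabla\Psi$ is totally symmetric up to such terms with $p+q=j-1$.
- The part of $2g^{\alpha\beta}\Gamma^\gamma_{\alpha i}$ symmetric in $\beta,\gamma$ is $-\partial_ig^{\beta\gamma}$.
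- Since $\det g=-1$, we have $g^{\alpha\beta}\partial_\alpha\Gamma^\gamma_{\beta i}=-\partial_i\partial_\alpha g^{\alpha\gamma}+O(|\mathrm{Rm}|+|\Gamma|^2)$.

They give
$$|\Box_\Lambda\Psi|\lesssim|\partial g^{\beta\gamma}\partial_\beta\Psi|+\big(|\partial\partial_\alpha g^{\alpha\gamma}|+|\Gamma|^2\big)|\Psi|+\sum_{p+q\le j}\Lambda^{j-p-q}|\nabla^p\mathrm{Rm}||\nabla^qf|.$$

By (3.4), the first term is $\lesssim\varepsilon^2\int_1^\Lambda\tau^{-2\delta}w_\tau W_\tau(\partial\Psi)\,d^\times\tau$.

The coefficient in the second term is $\lesssim\varepsilon^2\Lambda\int_1^\Lambda\tau^{-2\delta}w_\tau^2\,d^\times\tau$. Here we use (3.2). For $|\Gamma|^2$ we bound one factor by (2.7) and the other by (3.4) and (2.11).

The terms with $p\le J$ are handled by (3.2). This proves the first claim.

If $p>J$, then $q<J$. By (3.1) and (2.10), the term is
$$\lesssim\varepsilon^2w_\Lambda\sum_{p/2\le i\le p}\Lambda^{j+1-i}W_\Lambda(\nabla^ik).$$
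By the Codazzi equation, each covector $\nabla^ik$ is the gradient of a component of $\nabla^{i-1}k$, up to Christoffel and curvature terms. The curvature terms are cubic in $k$, and we bound their two factors of lowest order by (2.7). So all these errors are $O\big(\Lambda^{-2\sigma}\sum_{i'<i}\Lambda^{i-i'}|\nabla^{i'}k|\big)$. By (2.10) and (2.11), $\|W_\Lambda(\nabla^ik)\|\lesssim\Lambda^iE_j[k]$. This proves the second claim. ∎

## 4. Bilinear estimates

In this section functions are defined on $\mathbb R^d$. We use only (2.9), (3.4) and the slowness of the norms $W_\tau$.

Let $P_\lambda$, $\lambda=1,2,4,\dots$, be inhomogeneous space-time Littlewood–Paley projections. Let $\tilde P_\lambda$ be a fattened projection with symbol $1$ on $\lambda/16\le|\zeta|\le16\lambda$. Fix $\nu\le\Lambda$ and put
$$F^*(y)=\sup_{y'}\frac{|F(y')|}{1+\nu|y-y'|},\qquad Q_F(y,\xi)=\sup_{y'}\frac{|\xi\wedge\partial F(y')|}{1+\nu|y-y'|},$$
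$$\|F\|_{\mathcal M}^2=\sup_{y'}\int(1+|y-y'|^{\eta-1})|F(y)|^2dy,$$
$$\|f\|_X=\|f\|+\|\partial f\|_{\mathcal M}+\|\Box_\Lambda f\|+\varepsilon\sup_{\tau\le\Lambda}\|W_\tau(\partial f)\|.$$

**Proposition 5.** *Let $f,h\in H^\infty(\mathbb R^d)$, and suppose that*
$$\|h\|_{\mathcal M}+\sup_{\tau\le\nu}\big(\|w_\tau h\|+\nu^{-1}\|W_\tau(\partial h)\|\big)+\nu^{-1-\delta}\|\Box_\nu h\|_{N_\nu}+\|P_{>\nu^{1+\eta}}h\|_{C^2}\lesssim1.\tag{4.1}$$
*Then*
$$\|(\partial^ih)^*\,\partial f\|\lesssim\nu^{i+\kappa+2\delta/3}\|f\|_X\qquad(i=0,1,2),\tag{4.2}$$
$$\|Q_{\partial^ih}(\partial f)\|\lesssim\nu^{i+\frac{n+1}2+2\delta/3}\|f\|_X\qquad(i=0,1),\tag{4.3}$$
$$\|f\,\partial^ih\|\lesssim\nu^{i+\kappa-1+2\delta/3}\|f\|_X\qquad(i=1,2).\tag{4.4}$$

The proof takes five steps. Fix a real, even function $\omega\in C_c^\infty(\mathbb R^d)$, supported in a small ball, with $\int\omega^2=1$.

### Step 1. Weighted orthogonality

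Let $Q$ be $\tau$-slow, and let $V_\lambda$ have spectrum in $|\zeta|\sim\lambda$. Then
$$\Big\|Q\Big(\sum_{\lambda\ge\tau}V_\lambda\Big)\Big\|^2\lesssim\sum_{\lambda\ge\tau}\|Q(V_\lambda)\|^2,\qquad\sum_{\lambda\ge\tau}\|W_\tau(\tilde P_\lambda V)\|^2\lesssim\|W_\tau(V)\|^2.\tag{4.5}$$
Indeed,
$$\|Q(V)\|^2\approx\tau^d\iint Q\big(z,\check\omega(\tau(y-z))V(y)\big)^2\,dy\,dz.$$
For fixed $z$, the seminorm $Q(z,\cdot)$ is equivalent to a Hermitian one, with constants depending only on $d$. So Plancherel's theorem in $y$ gives the first bound. The second follows by duality, because the dual norms of $W_\tau$ are also $\tau$-slow.

### Step 2. Almost conserved currents

For dyadic $\lambda\ge2$ and $\theta\le1$, put $r=K/(\lambda\theta)$. For $\zeta\in\mathcal A_\lambda=\{\lambda/4\le|\zeta|\le4\lambda\}$ define
$$f_\zeta=\Pi_\zeta f=r^{d/2}\omega(r(D-\zeta))f,\qquad\mathbf j_\zeta=\lambda^{-1}\operatorname{Im}(\bar f_\zeta\,\partial f_\zeta).$$
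Let $\Lambda_*=\min(\Lambda,1/r)$, $G=G_{\Lambda_*}$, and
$$\mathcal B(y,\xi)=\varepsilon^2\int_{1\le\tau\le\Lambda_*}\tau^{-2\delta}w_\tau(y)W_\tau(y,\xi)\,d^\times\tau.$$
For $\mathcal S\subset\mathcal A_\lambda$ define the densities
$$\mathfrak e_{\mathcal S}=\int_{\mathcal S}|f_\zeta|^2d\zeta,\qquad\mathfrak e=\mathfrak e_{\mathcal A_\lambda},\qquad\mathfrak d=\int_{\mathcal A_\lambda}\big(|\operatorname{div}(G\mathbf j_\zeta)|+\mathcal B(\mathbf j_\zeta)\big)d\zeta.$$
Primed objects are defined in the same way, with $(h,\mu,\nu)$ in place of $(f,\lambda,\Lambda)$. We claim that
$$\theta\|\mathfrak d'\|_{L^1}\lesssim\nu^\delta(1+\nu/\mu)^2,\qquad\sum_{\lambda\ge2}\lambda^2\theta\|\mathfrak d\|_{L^1}\lesssim\|f\|_X^2.\tag{4.6}$$

Put
$$[F](y)^2=r^{-d}\int(1+|y-y'|/r)^{-10d}|F(y')|^2dy'.$$
The kernel of $\Pi_\zeta$ is $r^{-d/2}e^{i\zeta\cdot z}\check\omega(z/r)$. Plancherel's theorem in $\zeta$ therefore gives
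$$\|\Pi_\zeta F(y)\|_{L^2_\zeta}\lesssim[F](y).\tag{4.7}$$
Thus $\mathfrak e^{1/2}$ is bounded, up to a constant, by each of $[f]$, $\lambda^{-1}[\partial f]$ and $\lambda^{-1}[\tilde P_\lambda\partial f]$. Slowness gives
$$w_\tau(y_1)\le(1+\tau r)(1+|y-y_1|/r)(1+|y-y_2|/r)\,w_\tau(y_2),$$
and hence
$$\int[w_\tau q]\,[F]\,dy\lesssim(1+\tau r)\|q\|\,\|w_\tau F\|.\tag{4.8}$$

We have $\operatorname{div}(G\mathbf j_\zeta)=\lambda^{-1}\operatorname{Im}(\bar f_\zeta\operatorname{div}(G\partial f_\zeta))$. With $\tau$ restricted to $[1,\Lambda]$,
$$\operatorname{div}(G\partial f_\zeta)=\Pi_\zeta\Box_\Lambda f+\int_{\tau\le1/r}\operatorname{div}\big((H_\tau\Pi_\zeta-\Pi_\zeta H_\tau)\partial f\big)d^\times\tau-\int_{\tau>1/r}\operatorname{div}\Pi_\zeta(H_\tau\partial f)\,d^\times\tau.$$
For $\tau\le1/r$, (3.4) and slowness give
$$|(H_\tau(y)-H_\tau(y'))\xi|+r|\partial H_\tau(y)\xi|\lesssim\varepsilon^2\tau^{-2\delta}r\,(1+|y-y'|/r)^3\,w_\tau(y')W_\tau(y',\xi).$$
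For $\tau>1/r$ we use (3.4) directly. A derivative falling on the kernel costs $O(\lambda)$. So Plancherel's theorem in $\zeta$ yields
$$\mathfrak d\lesssim\mathfrak e^{1/2}\Big(\lambda^{-1}[\tilde P_\lambda\Box_\Lambda f]+\varepsilon^2\int_1^\Lambda\tau^{-2\delta}\min(r,\tau^{-1})\,[w_\tau W_\tau(\partial f)]\,d^\times\tau\Big).\tag{4.9}$$
The term $\mathcal B(\mathbf j_\zeta)$ obeys this bound too. Indeed, $W_\tau(\mathbf j_\zeta)\le\lambda^{-1}|f_\zeta|W_\tau(\Pi_\zeta\partial f)$, and we may apply Plancherel's theorem with a Hermitian norm equivalent to $W_\tau(y,\cdot)$.

Apply (4.8) and (4.9) to $h$. By (4.1),
$$\theta\|\mathfrak d'\|_{L^1}\lesssim\theta\mu^{-1}\nu^{1+\delta}(1+\nu r')+\theta r'\nu.$$
This is the first part of (4.6).

For $f$, the source term in (4.9) contributes $\sum_\lambda\|\tilde P_\lambda\partial f\|\|\tilde P_\lambda\Box_\Lambda f\|\lesssim\|f\|_X^2$. By (4.8), the contribution of a given $\tau$ to $\lambda^2\theta\|\mathfrak d\|_{L^1}$ is
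$$\lesssim\varepsilon^2\tau^{-2\delta}\|W_\tau(\partial f)\|^2.$$
We use this for the $O(\log2\tau)$ values $\lambda\le\tau^2$.

For $\lambda>\tau^2$, split $\partial f=\tilde P_\lambda\partial f+(1-\tilde P_\lambda)\partial f$. The first part contributes $\varepsilon^2\tau^{-2\delta}\|W_\tau(\tilde P_\lambda\partial f)\|^2$, which we sum by (4.5). The second part is annihilated by $\Pi_\zeta$, and interacts only with frequencies $\gtrsim\lambda$ of $H_\tau$. By (2.9) it contributes $\lesssim\lambda(\tau/\lambda)^4\|\partial f\|^2$, and the sum over $\lambda>\tau^2$ is $\lesssim\tau^{-2}\|\partial f\|^2$. Integration in $\tau$ proves (4.6).

Now put
$$\mathcal R_\theta=\iint|y-y'|^{\eta-1}\big(\theta\,\mathfrak d(y)\mathfrak e'(y')+\theta\,\mathfrak e(y)\mathfrak d'(y')+\mathfrak e(y)\mathfrak e'(y')\big)dy\,dy',\qquad\mathcal R_{\lambda\mu}=\sum_{1/\nu\le\theta\le1}\mathcal R_\theta.$$
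The weight $|y|^{\eta-1}$ belongs to the Muckenhoupt class $A_1$. So (4.7) and the weighted Littlewood–Paley inequality give
$$\sup_{y'}\sum_\lambda\lambda^2\int(1+|y-y'|^{\eta-1})\,\mathfrak e\,dy\lesssim\|\partial f\|_{\mathcal M}^2.$$
The corresponding integral of $\mathfrak e'$ is $\lesssim\|h\|_{\mathcal M}^2$. With (4.6) we obtain
$$\sum_{\lambda\ge2}\lambda^2\mathcal R_{\lambda\mu}\lesssim\nu^{\delta+\eta}(1+\nu/\mu)^2\|f\|_X^2.\tag{4.10}$$

### Step 3. The interaction estimate

Angles below are angles between lines. Let $\rho\ge\max(r,r',1/\nu)$. Suppose that all pairs in $\mathcal S\times\mathcal S'\subset\mathcal A_\lambda\times\mathcal A_\mu$ make an angle at least $\theta/2$. We claim that
$$\iint(\rho+|y-y'|)^{\eta-2}\,\mathfrak e_{\mathcal S}(y)\,\mathfrak e'_{\mathcal S'}(y')\,dy\,dy'\lesssim\theta^{-2}\mathcal R_\theta.\tag{4.11}$$
If $\rho\gtrsim\theta^2$, this holds with no angle condition, by the last term of $\mathcal R_\theta$.

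Fix $(\zeta,\zeta')\in\mathcal S\times\mathcal S'$. Let $e_1,e_2$ be a Euclidean orthonormal basis of the plane spanned by $m^{-1}\zeta,m^{-1}\zeta'$, with the same orientation. Write $Z=y-y'$ and $Z_i=Z\cdot e_i$. Define a weight and a one-form by
$$\Upsilon=(\rho^2+|Z|^2)^{\eta/2-1},\qquad\mathsf A=\Upsilon\,(Z_1dZ_2-Z_2dZ_1).$$
Then $|\mathsf A|\lesssim(\rho+|Z|)^{\eta-1}$, $|d\mathsf A|\lesssim\Upsilon$, and
$$d\mathsf A(e_1,e_2)=\Upsilon\Big(2-(2-\eta)\frac{Z_1^2+Z_2^2}{\rho^2+|Z|^2}\Big)\ge\eta\Upsilon.\tag{4.12}$$
Write $\mathbf j=\mathbf j_\zeta(y)$ and $\mathbf j'=\mathbf j'_{\zeta'}(y')$. Integration by parts in $y$ and $y'$ gives
$$\iint d\mathsf A(G\mathbf j,G'\mathbf j')=-\iint\Big(\mathsf A(G'\mathbf j')\operatorname{div}(G\mathbf j)+\mathsf A(G\mathbf j)\operatorname{div}(G'\mathbf j')\Big).\tag{4.13}$$

We compare both metrics with $\bar G=G_{\tau_0}(y)$, where $\tau_0=(\rho+|Z|)^{-1}$. Note that $\tau_0\le\min(\nu,1/r,1/r')$. Use (3.4) with $j=0$ for $\tau>\tau_0$. Use it with $j=1$, together with slowness, for $\tau\le\tau_0$. This gives
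$$|(G(y)-\bar G)\mathbf j|\lesssim(\rho+|Z|)\mathcal B(y,\mathbf j),\qquad|(G'(y')-\bar G)\mathbf j'|\lesssim(\rho+|Z|)\mathcal B'(y',\mathbf j').$$
Therefore (4.13) implies
$$\iint d\mathsf A(\bar G\mathbf j,\bar G\mathbf j')\lesssim\iint(\rho+|Z|)^{\eta-1}\Big[\big(|\operatorname{div}G\mathbf j|+\mathcal B(\mathbf j)\big)|\mathbf j'|+|\mathbf j|\big(|\operatorname{div}G'\mathbf j'|+\mathcal B'(\mathbf j')\big)\Big].\tag{4.14}$$

Next we bound the left side from below. The bivector $\bar G\zeta\wedge\bar G\zeta'$ equals $|\zeta\wedge\zeta'|\big(e_1\wedge e_2+O(\varepsilon^2)\big)$. By (4.12),
$$d\mathsf A(\bar G\zeta/\lambda,\bar G\zeta'/\mu)\ge c_n\eta\,\theta\,\Upsilon.$$
Moreover,
$$\mathbf j=\lambda^{-1}\zeta|f_\zeta|^2+\lambda^{-1}\operatorname{Re}\big(\bar f_\zeta(D-\zeta)f_\zeta\big).$$
The function $r(D-\zeta)f_\zeta$ is the convolution of $f_\zeta$ with an integrable kernel that decays rapidly at scale $r\le\rho$. Hence
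$$\int\Upsilon\,|\lambda^{-1}(D-\zeta)f_\zeta|^2dy\le C_n(\theta/K)^2\int\Upsilon|f_\zeta|^2dy,$$
and likewise for $h_{\zeta'}$. Since $K\gg1/\eta$, the left side of (4.14) is
$$\gtrsim\theta\iint\Upsilon\,|f_\zeta(y)|^2|h_{\zeta'}(y')|^2.$$

The same convolution bound lets us replace the factors $|\mathbf j|$ and $|\mathbf j'|$ on the right of (4.14) by $|f_\zeta|^2$ and $|h_{\zeta'}|^2$. Integration over $\mathcal S\times\mathcal S'$ proves (4.11).

### Step 4. Dyadic estimates

Let $f^\lambda$ denote any of the functions $\lambda^{-i}\partial^iP_\lambda f$ with $i\le2$, and define $h^\mu$ similarly. Let $\lambda\ge2$, $2\le\mu\le\nu^{1+\eta}$ and $R\ge1/\nu$. We claim that
$$\Big\|\sup_{|z|\le R}|f^\lambda\,h^\mu(\cdot+z)|\Big\|^2\lesssim\nu^{2\eta}(\mu^dR^2+\mu^{2\kappa})\mathcal R_{\lambda\mu},\tag{4.15}$$
$$\Big\|\sup_{|z|\le R}|\partial f^\lambda\wedge\partial h^\mu(\cdot+z)|\Big\|^2\lesssim\nu^{2\eta}\lambda^2\mu^2(\mu^dR^2+\mu^{n-1})\mathcal R_{\lambda\mu}.\tag{4.16}$$

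Let $\theta_0$ be the least dyadic number $\ge\mu^{-1/3}$. Take a smooth angular Whitney decomposition
$$1=\sum_{\theta_0\le\theta\le1}\sum_i\chi_{\theta,i}(\zeta)\chi'_{\theta,i}(\zeta').$$
The symbols are homogeneous of degree zero and smooth at angular scale $\theta$. The two symbols with index $(\theta,i)$ are supported in a common double cone of aperture $O(\theta)$. For fixed $\theta$ these cones have bounded overlap. If $\theta>\theta_0$, the two supports make an angle at least $\theta$.

Fix $\theta$. Split the indices $i$ into $O(1)$ classes, so that the cones within a class are $\theta$-separated, and fix one class. Put $f_i=\chi_{\theta,i}(D)f^\lambda$ and $h_i=\chi'_{\theta,i}(D)h^\mu$. Let $\mathcal S_i$ be the $1/r$-neighbourhood of the support of the multiplier $f\mapsto f_i$, and put $\mathcal S=\bigcup_i\mathcal S_i$. Define $\mathcal S'$ similarly. Then (4.11) applies. For $\theta>\theta_0$ the angle condition holds, and for $\theta=\theta_0$ we have $r'\gtrsim\theta^2$.

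Put $R_1=\max(R,r')$ and $\rho=\max(R_1,r)$. For a ball $B$ with radius $R_1$ and centre $y_B$, put $\Theta_\rho=(1+|y-y_B|/\rho)^{-2d}$, and define $\Theta_{R_1}$ in the same way. Then
$$\sup_{2B}\sum_i|h_i|^2\lesssim\mu^d\theta^n\int\Theta_{R_1}\mathfrak e'_{\mathcal S'},\qquad\int_B\sum_i|f_i|^2\lesssim(R_1/\rho)^n\int\Theta_\rho\,\mathfrak e_{\mathcal S}.\tag{4.17}$$

To prove (4.17), note that $f_i$ is unchanged if $f$ is replaced by $\int_{\mathcal S_i}\Pi_\zeta f_\zeta\,d\zeta$. The multiplier $f\mapsto f_i$ has an integrable kernel decaying rapidly beyond scale $r$. So the weighted dual of (4.7) gives
$$\int\Theta_\rho|f_i|^2\lesssim\int\Theta_\rho\,\mathfrak e_{\mathcal S_i}.$$
Multiply $f_i$ by a Schwartz function centred at $y_B$, of scale $\rho$, with spectrum in $|\zeta|\le1/\rho$ and modulus $\gtrsim1$ on $2B$. The product has spectrum in a box of size $O(\lambda)\times O(\lambda\theta)^n$. Bernstein's inequality in the $n$ short directions gives the second bound. The same argument for $h_i$, with Bernstein's inequality in all directions, gives the first.

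Now use
$$\Big|\sum_if_i(y)h_i(y')\Big|^2\le\sum_i|f_i(y)|^2\sum_i|h_i(y')|^2,$$
and sum (4.17) over a boundedly overlapping cover by balls $B$. By (4.11), and because $n\ge2$, the contribution of this class to the left side of (4.15) is
$$\lesssim\mu^d\theta^n(R_1/\rho)^n\rho^{2-\eta}\theta^{-2}\mathcal R_\theta\lesssim\nu^\eta\big(\mu^dR^2+\mu^{n-1}\theta^{n-4}\big)\mathcal R_\theta.\tag{4.18}$$
For $\theta\ge\mu^{-1/3}$ we have $\theta^{n-4}\le\mu^{2\ell}$. Summation over the $O(\log2\nu)$ angles proves (4.15).

For (4.16), split both gradients into components parallel and orthogonal to the axis of the $i$-th cone. The parallel components have zero wedge product. The orthogonal components are smaller by a factor $\theta$, and have symbols of the same type. So (4.18) is multiplied by $\lambda^2\mu^2\theta^2$, and $\theta^{n-2}\le1$. This proves (4.16).

Estimate (4.11) is symmetric in $f$ and $h$, so we may exchange their roles in this step. Taking $R=1/\nu$ gives
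$$\|f^\lambda h^\mu\|^2\lesssim\nu^{2\eta}\lambda^{2\kappa}\mathcal R_{\lambda\mu}\qquad(2\le\lambda\le\nu).\tag{4.19}$$

### Step 5. Summation

The pieces $P_1h$ and $P_{>\nu^{1+\eta}}h$ are bounded in $C^2$, so their contributions are acceptable. There remain $O(\log2\nu)$ values of $\mu$. For these, since $\kappa\ge1$ and $R\ge1/\nu$,
$$(\mu^dR^2+\mu^{2\kappa})(1+\nu/\mu)^2\lesssim\nu^{2\kappa+C\eta}(\nu R)^2,$$
$$\mu^2(\mu^dR^2+\mu^{n-1})(1+\nu/\mu)^2\lesssim\nu^{n+1+C\eta}(\nu R)^2,$$
with $C=C(n)$.

The seminorms in (4.2) and (4.3) are $\nu$-slow. By (4.5) we may square-sum over $\lambda$, at the cost of a factor $\log2\nu$. Split the supremum over $y'$ into the region $|y-y'|\le1/\nu$, the dyadic regions $|y-y'|\sim R$ with $1/\nu\le R\le1$, and the region $|y-y'|\ge1$.

- For $|y-y'|\ge1$, use $\|h^\mu\|_{L^\infty}^2\lesssim\mu^d$.
- For $\lambda=1$, use $\|\partial P_1f\|_{L^\infty}\lesssim\|f\|$ and $\|\sup_{|z|\le R}|h^\mu(\cdot+z)|\|^2\lesssim(1+\mu R)^d\lesssim1+\mu^dR^2$.
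- In all other cases, use (4.15), (4.16) and (4.10).

The total loss is $\nu^{\delta/2+C\eta}\le\nu^{2\delta/3}$. This proves (4.2) and (4.3).

For (4.4), slowness gives
$$\|(\partial^ih)^*P_{>\nu}f\|\lesssim\nu^{-1}\|(\partial^ih)^*\partial f\|,$$
so this part follows from (4.2). For $2\le\lambda\le\nu$, (4.19) and (4.10) give
$$\|P_\lambda f\,\partial^iP_\mu h\|\lesssim\nu^{\delta/2+C\eta}\lambda^{\kappa-1}\mu^i(1+\nu/\mu)\|f\|_X.$$
This suffices because $i\ge1$ and $\kappa\ge1$. For $\lambda=1$, put $P_1f$ in $L^\infty$. Proposition 5 is proved. ∎

## 5. Linear estimates

**Lemma 6.** *Let $\psi$ be a smooth solution of $\Box_\Lambda\psi=0$ on $\mathbb R^d$. For any slice $\Sigma_{t_0}$ of $D_\Lambda$, with norms taken on $D_\Lambda$,*
$$\sup_t\|\psi\|_{H(t)}+\sup_{\nu\le\Lambda}\nu^{\delta/3}\big(\|W_\nu(\partial\psi)\|+\|b_\nu\psi\|\big)\lesssim\|\psi\|_{H(t_0)}.$$

*Proof.* Let $\mathcal E$ be the supremum of $\|(\psi,\partial\psi)\|_{L^2(\Sigma)}$ over graphs $\Sigma\subset\{|y^0|\le6\}$ of slope at most $\frac12$. Let $f$ be $\psi$ times a cutoff in $y^0$ that equals $1$ on $[-5,5]$ and is supported in $[-6,6]$. Put $\mathcal W=\sup_{\nu\le\Lambda}\|W_\nu(\partial f)\|$. Both quantities are finite, and $\|f\|_X\lesssim\mathcal E+\varepsilon\mathcal W$.

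Fix $\nu\le\Lambda$. On $D_\nu$ take a cutoff $\chi(t)$ at scale $1/\nu$, equal to $1$ for $|t|\le1$ and vanishing near $\partial D_\nu$. Let $h$ be any component of
$$\varepsilon^{-1}\nu^{s_1-j}\chi\nabla^j\phi^\nu,\qquad j\le J.$$
We check (4.1).

- The first two terms are bounded by (B2). When a derivative falls on $\chi$, use $W_\nu(\xi)\lesssim\nu^{1/2}|\xi|$ and the fact that the layer $\{|t|\ge1\}$ has width $1/\nu$.
- The third term is bounded by Lemma 4 and (B2), apart from the commutator with $\chi$. That commutator has $L^2$ norm $O(\nu^{3/2})$ and is supported where $w_\nu\gtrsim\nu^{1/2-\delta}$.
- By (2.8), the last term is $O(\nu^{C(n)-\eta J/2})$.

Let $i\le J+2$ and $j=\min(i,J)$. Then $\partial^i\phi$ differs from $\partial^{i-j}$ of a component of $\nabla^j\phi$ by terms containing $\Gamma$. By (2.7), these terms and their gradients gain $\nu^{-2\sigma}\le\nu^{-\ell}$. In the layer we use (2.7) directly. Hence
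$$W^0_\nu(\xi)\lesssim\nu^{-\delta}\sum_h\Big(\sum_{i\le2}\nu^{-i-\kappa}(\partial^ih)^*|\xi|+\sum_{i\le1}\nu^{-i-\frac{n+1}2}Q_{\partial^ih}(\xi)\Big)+\frac{\nu^{1/2-\delta}|\xi|}{1+\nu\operatorname{dist}(y,\partial D_\nu)}.$$
Apply Proposition 5 to the sum. For the last term, integrate over translates of the two boundary graphs. This gives
$$\|W^0_\nu(\partial f)\|\lesssim\nu^{-\delta/3}(\mathcal E+\varepsilon\mathcal W).$$
The same bound follows for $W_\nu$, since $\delta/3<\frac12-\sigma$.

By (4.4), the same bound holds for $\|b_\nu f\|$ outside the layer. For $p\ge2$, (B2) and (2.7) give $\|b_\nu\|_{L^p(\Sigma_t)}\lesssim\nu^{3/2-n/p-\delta}$. Take $p$ slightly larger than $n$. Then Sobolev embedding on the slices bounds the contribution of the layer by $\nu^{-\delta/2}\mathcal E$.

Absorbing $\varepsilon\mathcal W$, we get $\mathcal W\lesssim\mathcal E$. Finally, multiply the equation by $\partial_0\psi$ and integrate between two graphs. The bulk term is $\pm\frac12\partial_0G_\Lambda^{\alpha\beta}\partial_\alpha\psi\,\partial_\beta\psi$. So (3.4), together with integration in $y^0$ to bound $\psi$ itself, gives
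$$\mathcal E^2\lesssim\|\psi\|_{H(t_0)}^2+\varepsilon^2\mathcal W^2.$$
The last term is absorbed. ∎

For a time interval $I$, let $D(I)=D_\Lambda\cap\{t\in I\}$, and let $S^1(I)$ be the $S^1$ norm on $D(I)$. Fix an interval $I_0$. Let $\|F\|_{\mathcal N}$ be the infimum of $\|p\|_{L^2(I_0)}$ over functions $p(t)\geq0$ such that
$$\Big|\int_{D(I)}F\,\partial_0\psi'\,dy\Big|\le\|p\|_{L^2(I)}\|\psi'\|_{S^1(I)}\tag{5.1}$$
for all intervals $I\subset I_0$ and all smooth $\psi'$. By Cauchy–Schwarz, this quantity satisfies Minkowski's integral inequality, and $\|F\|_{\mathcal N}\lesssim\|F\|_{N_\Lambda}$.

**Lemma 7.** *For smooth $\psi$ and $t_0\in I_0$,*
$$\|\psi\|_{S^1(I_0)}\lesssim\|\psi\|_{H(t_0)}+\|\Box_\Lambda\psi\|_{\mathcal N}.$$
*The same estimate holds with $\Box_\Lambda+U^\Lambda$ in place of $\Box_\Lambda$.*

*Proof.* We use the Christ–Kiselev argument [CK], with a logarithmic loss as in [HHK]. By Lemma 6 and time reversal, it suffices to consider zero data at the left endpoint.

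Let $F=\Box_\Lambda\psi$, and let $p$ satisfy (5.1). Let $\psi_I$ solve $\Box_\Lambda\psi_I=F$ on $D(I)$, with zero data at the left endpoint of $I$. Add to $p$ an arbitrarily small multiple of $1+\|F\|_{L^2(\Sigma_t)}$. The classical energy estimate then shows that
$$C_1=\sup_I\sup_{t\in I}\|\psi_I\|_{H(t)}\big/\|p\|_{L^2(I)}$$
is finite.

Fix $I$ and normalize $\|p\|_{L^2(I)}=1$. Bisect $I$ repeatedly into intervals of equal $p^2$-mass, up to generation $i_0$. Then $(\psi_I,\partial\psi_I)$ is the sum of two kinds of pieces:

- for each pair of siblings $I'<I''$, the free continuation of $\psi_{I'}$, restricted to $D(I'')$;
- for each interval $I'$ of generation $i_0$, the function $\psi_{I'}$ on $D(I')$.

The pieces of generation $i$ have disjoint supports, and each has energy norm $\lesssim C_12^{-i/2}$. Apply Lemma 6 to the first kind and (2.11) to the second. This gives
$$\|W_\nu(\partial\psi_I)\|+\|b_\nu\psi_I\|\lesssim C_1\big(i_0\nu^{-\delta/3}+\nu^{3/2}2^{-i_0/2}\big).$$
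Choose $i_0$ to be a large multiple of $\log2\nu$. Then $\|\psi_I\|_{S^1(I)}\lesssim C_1$. The energy identity, (3.4) and (5.1) now give $C_1^2\lesssim C_1+\varepsilon^2C_1^2$. So $C_1\lesssim1$, which proves the first claim.

For the second claim it suffices to show that
$$\|U^\Lambda\psi\|_{\mathcal N}\lesssim\varepsilon^2\|\psi\|_{S^1(I_0)}.$$
Put $V_\nu=A_\nu\psi$. By (2.6),
$$U^\Lambda\psi=\int_1^\Lambda\big(\partial_\alpha V_\nu^\alpha-A_\nu^\alpha\partial_\alpha\psi+2\phi^\nu\operatorname{tr}(k^\nu)^3\,\psi\big)d^\times\nu.$$

By $|\phi k|\lesssim\nu^{-2\sigma}$ and (3.3), the integral of the last term is $\lesssim\varepsilon^2\int_1^\Lambda\tau^{-2\delta}w_\tau b_\tau|\psi|\,d^\times\tau$. This is acceptable in $N_\Lambda$.

By (3.1) and (2.10),
$$|\xi_\alpha\partial^jA_\nu^\alpha|\lesssim\varepsilon^2\nu^{j-1-2\delta}b_\nu W_\nu(\xi)\qquad(j=0,1).$$
Since $b_\nu\lesssim\nu w_\nu$, the middle term is also acceptable in $N_\Lambda$.

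For the first term, put $q=\varepsilon^2\nu^{-2\delta}(b_\nu|\psi|+w_\nu|\partial\psi|)$. Then
$$\nu|\xi_\alpha V^\alpha|+|\xi_\alpha\partial V^\alpha|\lesssim q\,W_\nu(\xi),\qquad\nu|V|+|\partial V|\lesssim\nu^{1/2}q.$$
If $|I|\le1/\nu$, this gives $\|\partial V\|_{L^1(I;L^2)}\lesssim\|q\|_{L^2(D(I))}$. If $|I|>1/\nu$, use
$$\partial_\alpha V^\alpha\,\partial_0\psi'=\partial_0V^\alpha\,\partial_\alpha\psi'+\partial_\alpha(V^\alpha\partial_0\psi')-\partial_0(V^\alpha\partial_\alpha\psi').$$
The first term on the right is $O(q\,W_\nu(\partial\psi'))$. The boundary terms are controlled by
$$\sup_{t\in I}\|V\|_{L^2(\Sigma_t)}\lesssim\nu^{1/2}\|V\|_{L^2(D(I))}+\nu^{-1/2}\|\partial V\|_{L^2(D(I))}\lesssim\|q\|_{L^2(D(I))}.$$
So in both cases (5.1) holds for $F=\partial_\alpha V^\alpha$ with $p(t)=C\|q\|_{L^2(\Sigma_t)}$. Since $\|q\|\lesssim\varepsilon^2\nu^{-2\delta}\|\psi\|_{S^1(I_0)}$, we can integrate in $\nu$. ∎

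## 6. Proof of Proposition 2

**The $H^1$ and $L^2$ estimates.** If $v$ solves the linearization of (2.1) at $u^\Lambda$, then $\phi=\langle\mathbf e,\mathbf n\rangle v$ solves $(\Box_\Lambda+U)\phi=0$. By (2.1) and (2.4), $\partial^2u^\Lambda(t)$ is bounded in $L^p$ for some $p>n$. Hence multiplication by smooth functions of $\partial u^\Lambda$ is bounded in the energy norm and in $H^{\pm1}(\mathbb R^n)$. Lemma 7 therefore gives (2.3).

Next let $(\Box_\Lambda+U)\psi=F$ between $t=0$ and $t=t_1$, with $\psi=0$ and $\partial_t\psi=\psi_1$ at $t_1$. Apply Green's identity to $\phi$ and $\psi$. In the $x$ coordinates, with $\psi=\langle\mathbf e,\mathbf n\rangle\tilde\psi$, the boundary term at $t=0$ is
$$\int\langle\mathbf e,\mathbf n\rangle^2\sqrt{|\det g|}\,g^{0\beta}\big(\tilde\psi\,\partial_\beta v-v\,\partial_\beta\tilde\psi\big)dx.$$
By Lemma 7 it is $\lesssim\|v[0]\|_{\mathcal H^0}\big(\|\psi_1\|_{L^2}+\|F/w_\nu\|\big)$ for each $\nu\le\Lambda$. By duality,
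$$\|\phi\|_S\lesssim\|v[0]\|_{\mathcal H^0}.\tag{6.1}$$

**Derivatives up to order $J$.** Take $v=v^\Lambda$. The data of $u^\Lambda$ and $v^\Lambda$ have frequencies $O(\Lambda)$. Using the equations for the time derivatives, we find
$$\|\nabla^j\phi\|_{H(0)}\lesssim\Lambda^{j+1}\|v[0]\|_{\mathcal H^0},\qquad\|\nabla^jk\|_{H(0)}\lesssim\varepsilon_0\Lambda^{j+1}\qquad(j\le2J).$$
Lemmas 4 and 7 and (6.1) give $E_J[\phi]\lesssim\|v[0]\|_{\mathcal H^0}+\varepsilon^2E_J[\phi]$. Hence
$$E_J[\phi^\Lambda]\lesssim\|v^\Lambda[0]\|_{\mathcal H^0}\lesssim\varepsilon_0\Lambda^{-s_0}.$$
Returning to the $x$ coordinates with (2.4) gives (2.2). This improves (B2) and the first part of (B1).

**Derivatives up to order $2J$.** Since $s_0>2$, integration of (2.2) gives $\|u^\Lambda\|_{(2)}\lesssim\varepsilon_0$. By (2.11), $\|k\|_S\lesssim\varepsilon_0\Lambda^{1/2}$. Lemmas 4 and 7 now give
$$E_{2J}[k]+\Lambda^2E_{2J}[\phi]\lesssim\varepsilon_0\Lambda^{1/2}.$$
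In the $x$ coordinates, $\nabla^jk$ and $\nabla^j\phi$ equal $\langle\mathbf e,\mathbf n\rangle\partial^{j+2}u$ and $\langle\mathbf e,\mathbf n\rangle\partial^jv$, plus products of derivatives of lower order. In each product, (2.4) applies to all factors except the one of highest order. Induction on $j\le2J$ yields
$$\|u^\Lambda\|_{(j+2)}+\Lambda^2\|v^\Lambda\|_{(j)}\lesssim\varepsilon_0\Lambda^{j+1/2}.$$
This improves the second part of (B1).

**Continuation.** The assumptions hold for $L$ near $1$, where $u^\nu=0$. Suppose they hold up to $L$. Then they hold with $C\varepsilon_0\le\varepsilon/2$ on the right in place of $\varepsilon$. By classical stability the family continues beyond $L$. The quantities in (B1) and (B2) are continuous in the parameter, so both assumptions persist.

If they hold for all $\nu<L$, then the $u^\nu$ converge in $\|\cdot\|_{(2J)}$ on $\Omega_L$. So $u^L$ exists, is smooth, and satisfies them too. Hence they hold for all $L$. ∎

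## 7. Proof of Theorem 1

**Small data.** Let $\|\mathbf u\|_{\mathcal H^{s_0}}\le\varepsilon_0$ and $\mathbf u\in\mathcal H^{s'}$, where $s_0\le s'<J$. Put $c_\nu=\|v^\nu[0]\|_{\mathcal H^{s'}}$. Then $\int c_\nu^2\,d^\times\nu\lesssim\|\mathbf u\|_{\mathcal H^{s'}}^2$. By (2.2),
$$\|v^\nu[t]\|_{\mathcal H^j}\lesssim\nu^{j-s'}c_\nu\qquad(j=1,J).$$
Schur's test gives
$$\sup_{|t|\le1}\|(u^{\Lambda'}-u^\Lambda)[t]\|_{\mathcal H^{s'}}^2\lesssim\int_\Lambda^{\Lambda'}c_\nu^2\,d^\times\nu.\tag{7.1}$$
So $u^\Lambda$ converges in $C([-1,1];\mathcal H^{s'})$ to a solution $u$ with data $\mathbf u$, and $\|u[t]\|_{\mathcal H^{s'}}\lesssim\|\mathbf u\|_{\mathcal H^{s'}}$. Regularity of order $s'\ge J$ propagates by the classical energy estimates, because $\partial^2u$ is then bounded.

Join two small data by a line segment and integrate (2.3) along it. This shows that $\mathbf u\mapsto u^\Lambda$ is Lipschitz in $\mathcal H^1$, uniformly in $\Lambda$. The same is then true of $\mathbf u\mapsto u$. For fixed $\Lambda$, interpolation with the $\mathcal H^J$ bound shows that $\mathbf u\mapsto u^\Lambda$ is continuous in $\mathcal H^s$. By (7.1), $u^\Lambda\to u$ uniformly on compact sets of data. So $\mathbf u\mapsto u$ is continuous in $\mathcal H^s$.

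**Large data.** We localize as in [AIT]. Let $u[0]\in\mathcal U_M$ and let $r>0$ be small. For $x_i\in r\mathbb Z^n$ put
$$l_i=u_0(x_i)+\nabla u_0(x_i)\cdot(x-x_i)+tu_1(x_i).$$
Let $\mathbf u_i$ be the data of $r^{-1}(u-l_i)(rt,x_i+rx)$, multiplied by a fixed cutoff equal to $1$ on $|x|\le10n$. Since $0<s_0-s_c<1$, scaling and Sobolev embedding give
$$\|\mathbf u_i\|_{\mathcal H^{s_0}}\lesssim r^{s_0-s_c}M,\qquad\sum_i\Big(\|\mathbf u_i\|_{\mathcal H^s}^2+|(u_0,\nabla u_0,u_1)(x_i)|^2\Big)\lesssim_r\|u[0]\|_{\mathcal H^s}^2.\tag{7.2}$$
The second bound also holds for every larger exponent.

The graph of $l_i$ is a uniformly time-like plane. Choose Lorentz orthonormal coordinates on it whose time coordinate is a positive multiple of $t$, and complete them with the unit normal. The vertical direction becomes a nonzero multiple of some $\mathbf e=(c,1)$. The vector $c$, these linear changes and their inverses are bounded in terms of $M$.

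So for small $r=r(M)$ the small data result applies to every $\mathbf u_i$. It gives solutions of (1.1) for $|t|\le T(M)\le r$ whose data agree with $u[0]$ on $B(x_i,10nr)$.

For smooth data, these solutions agree on the overlaps of the balls $B(x_i,5nr)$, by finite speed of propagation. They patch to a smooth solution, and (7.2) gives the bound in (1).

For data that are close in $\mathcal H^{s_0}$ we may use the same functions $l_i$. Then convergence of data in $\mathcal H^s$ gives convergence of $(\mathbf u_i)_i$ in $\ell^2\mathcal H^s$. Each local solution converges, and the linear $\mathcal H^s$ bound makes the tails in $i$ uniformly small. Hence the solution map extends continuously to $\mathcal U_M$, and is still given by patching. This proves (1) and (2).

For (3), suppose first that the two data are close in $\mathcal H^1$. By interpolation they are close in $\mathcal H^{s_0}$, and we square-sum the local Lipschitz bounds. Otherwise (3) follows from (1). ∎
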